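# K-theoretic classification of fusion category actions beyond inductive limits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify actions of unitary fusion categories on simple AF-algebras, and more generally on classifiable algebras of tracial rank zero, with no inductive limit assumption on the action. We require that the action be strongly outer, or that its crossed products lie in the same class. The invariant is the ordered K-theory of the crossed products together with the equivariant KK-class. We also extend the classification of AF-actions to a class of actions on arbitrary separable unital C\*-algebras, defined by a Rokhlin-type condition.

## 1. Introduction

An action of a unitary fusion category $\mathcal C$ on a unital C\*-algebra $A$ is a unitary tensor functor $F:\mathcal C\to\mathrm{Bim}(A)$. Each Q-system $Q$ in $\mathcal C$ has a realization $|Q|_F$, which generalizes the crossed product. Chen, Hernández Palomares and Jones [CHJ] assembled the ordered groups $K_0(|Q|_F)$ into a pointed invariant $(\widehat F,[A])$. They proved that it is complete for *AF-actions*, the inductive limits of finite dimensional actions.

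That hypothesis is a real restriction, since Blackadar's symmetry of the CAR algebra [Bl] is strongly outer but is not an AF-action. Beyond AF-actions, Girón Pacheco and Szabó [GS] classified anomalous finite group actions with the Rokhlin property, extending Izumi's theorem [Iz2]. Gardella [Ga] classified strongly outer amenable actions of groups with the Haagerup property on finite classifiable algebras. For fusion categories, the theory $KK^{\mathcal C}$ [AKK], its stable uniqueness theorem [GKN] and the intertwining arguments [GN] are available. To our knowledge, they have not yet led to a classification in the stably finite case.

Let $\mathsf{TAF}$ be the class of unital, separable, simple, nuclear, infinite dimensional C\*-algebras of tracial rank zero that satisfy the UCT. It contains the unital infinite dimensional simple AF-algebras and the irrational rotation algebras. An action $G$ is *outer* if it is fully faithful. It is *strongly outer* if, for every extreme tracial state $\tau$ and every simple $c\ne1$, the completion of $G(c)$ in the inner product $\tau(\langle\cdot,\cdot\rangle)$ has no nonzero central vector. Our main result is the following.

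**Theorem A.** *Let $\mathcal C\overset{F}{\curvearrowright}A$ and $\mathcal C\overset{G}{\curvearrowright}B$ be actions with $A,B\in\mathsf{TAF}$. Assume that either*

*(a) $F$ and $G$ are strongly outer, or*

*(b) $|Q|_F$ and $|Q|_G$ belong to $\mathsf{TAF}$ for every connected Q-system $Q$.*

*Then $F$ and $G$ are equivalent if and only if some invertible $\kappa\in KK^{\mathcal C}(A,B)$ induces an isomorphism $(\widehat F,[A])\cong(\widehat G,[B])$. In case (a) it suffices that $\kappa$ induce a unital order isomorphism $K_0(A)\cong K_0(B)$.*

The trace simplices and the actions on them are arbitrary, and no equivariant UCT is assumed. For an outer action on a simple algebra, the realizations of connected Q-systems are simple [Iz1]. Thus (b) covers all outer actions on infinite dimensional simple AF-algebras whose realizations are AF. Section 6.2 removes outerness from this last statement. For a torsion-free category, such as $\mathsf{Fib}$, condition (b) is automatic.

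**Corollary B.** *Let $\mathcal C$ be torsion-free. Two arbitrary actions of $\mathcal C$ on algebras in $\mathsf{TAF}$ are equivalent if and only if some $KK^{\mathcal C}$-equivalence induces a unital order isomorphism on $K_0$.*

Say that $G$ is in the *bootstrap class* if $KK^{\mathcal C}(B,D)=0$ for every separable $\mathcal C$-algebra $D$ whose realizations all have zero K-theory. For such actions, the invariant of [CHJ] is still complete when only one of the two actions is known to be AF.

**Theorem C.** *Let $F$ be an AF-action. Let $G$ be an action in the bootstrap class such that $|Q|_G$ is an infinite dimensional simple AF-algebra for every connected $Q$. Then $F$ and $G$ are equivalent if and only if $(\widehat F,[A])\cong(\widehat G,[B])$.*

Our last theorem assumes neither simplicity nor nuclearity. It concerns *split* actions (Definition 3.1), which include AF-actions and Rokhlin actions. It contains [CHJ, Theorem A] as a special case.

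**Theorem D.** *Let $F$ and $G$ be actions on separable unital C\*-algebras, both split for the Q-systems $Q_1=1,Q_2,\dots,Q_r$. They are equivalent if and only if there are Morita equivalences from $|Q_i|_F$ to $|Q_i|_G$, preserving the unit for $i=1$, that intertwine the realizations of all $Q_i$-$Q_j$ bimodules up to approximate unitary equivalence.*

To prove Theorem A, we show that every action satisfying (a) or (b) is split up to a tracially small remainder. This uses Popa's local quantization method [Po] for one trace at a time. We then glue over the traces with approximately central projections, in the spirit of [CETWW]. The split part absorbs the extra summand in the stable uniqueness theorem, just as finite dimensional summands do in the nonequivariant work of Lin [Li], Dadarlat and Eilers [DE], and Dadarlat [Da].

We do not obtain a classification of all actions on simple AF-algebras. An action that is not strongly outer and has a crossed product outside $\mathsf{TAF}$ is in general not covered. We also do not know whether the bootstrap hypothesis in Theorem C can be removed.

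### 1.1. The case of group actions

For a finite group $\Gamma$, the realizations are the twisted crossed products by subgroups, and equivalence is cocycle conjugacy. Being split for the trivial Q-system alone is the Rokhlin property. Case (a) of Theorem A then falls within the scope of [Ga]. Case (b) goes beyond [Ga] already for groups, since it allows outer actions that are weakly inner.

### Outline

Section 2 collects preliminaries, and Section 3 proves Theorem D. Section 4 establishes the tracial splitting. Theorems A and C are proved in Section 5. Section 6 treats torsion-free categories and actions that are not outer.

## 2. Preliminaries

Throughout, $\mathcal C$ has global dimension $\mu$, and $F,G$ are actions on separable unital C\*-algebras $A,B$.

**Morphisms.** The category $\mathrm{Mod}(A)$ of finitely generated projective Hilbert modules is a $\mathcal C$-module category under $Y\lhd c=Y\boxtimes F(c)$. A *morphism* $\phi:F\to G$ is a module $*$-functor $\mathrm{Mod}(A)\to\mathrm{Mod}(B)$, or equivalently an equivariant correspondence. It is *unital* if $\phi(A)\cong B$. We write $\phi\le\psi$ if $\phi$ is unitarily isomorphic to a direct summand of $\psi$.

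**Realizations.** Fix a list $\mathcal Q=(Q_1,\dots,Q_r)$ of connected Q-systems with $Q_1=1$. Call it *complete* if it represents every Morita class of connected Q-systems. Let $\mathcal E_{ij}$ be the category of $Q_i$-$Q_j$ bimodules, and let $\mathcal E=\bigoplus\mathcal E_{ij}$. The simple objects $1_i\in\mathcal E_{ii}$ are called *units*. We use standard solutions $R_c$ of the conjugate equations, so that
$$\|R_c\|^2=d_c,\qquad\sum_{c\in\mathrm{Irr}(\mathcal E_{ij})}d_c^2=\mu .$$
Put $K=r\mu$.

Set $A_i=|Q_i|_F$ and $\mathbf A=\bigoplus A_i$, and define $B_i,\mathbf B$ likewise. Realization extends $F$ to an action of $\mathcal E$ on $\mathbf A$ [CHJP]. Passing to $Q_i$-modules extends morphisms and their intertwiners uniquely from $\mathcal C$ to $\mathcal E$, and we identify the two descriptions.

A *plain functor* is a direct sum of $*$-functors $\mathrm{Mod}(A_i)\to\mathrm{Mod}(B_i)$, with no equivariance required. Every morphism has an underlying plain functor $U\phi=\bigoplus U_i\phi$.

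**Sequences.** For a module category $\mathcal N$, let $\mathcal N_\infty$ have sequences of objects as objects, and bounded sequences of arrows modulo null sequences as arrows. This is an idempotent complete module category. Let $\iota:\mathcal N\to\mathcal N_\infty$ be the constant embedding.

An *approximate morphism* is a module $*$-functor $\mathrm{Mod}(A)\to\mathrm{Mod}(B)_\infty$. Approximate plain functors are defined in the same way. Two functors are approximately unitarily equivalent, written $\phi\approx\psi$, exactly when $\iota\phi\cong\iota\psi$.

Any countable family of arrows in $\mathrm{Mod}(B)_\infty$ lies in a module subcategory $\mathrm{Mod}(S)$. Here $S$ is a separable unital subalgebra of some $\prod M_{k_n}(B)/\bigoplus M_{k_n}(B)$, with the restricted action.

**Lemma 2.1.** *Let $\mathcal S\subseteq(\mathcal N_\infty)_\infty$ be a separable module subcategory, with outer index $m$ and inner index $n$. There is a function $\nu$ such that evaluation along any sequence $(m_l,n_l)$ with $m_l\to\infty$ and $n_l\ge\nu(m_l)$ defines a module $*$-functor $\mathcal S\to\mathcal N_\infty$.*

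*Proof.* Choose a countable dense $\mathbb Q[i]$-linear $*$-subcategory closed under the action, and lift its arrows to arrays $(x_{m,n})$. There are countably many algebraic relations and norm bounds to preserve. Each holds with an error that tends to zero as $m\to\infty$, provided $n$ is large in terms of $m$. Choose $\nu(m)$ to serve the first $m$ of them. Evaluation then extends by continuity and by passing to summands. ∎

We call the choice $m_l=l$, with $n_l$ large, a *fast diagonal*. The choice $n_l=l$, with $m_l\to\infty$ slowly, is a *slow diagonal*.

### 2.1. Induction

For a plain functor $\rho$, possibly approximate, put
$$I\rho(Y)=\bigoplus_{c\in\mathrm{Irr}(\mathcal E)}\rho(Y\lhd\bar c)\lhd c .$$
The Frobenius isomorphisms, normalized to be unitary, make $I\rho$ a module functor. This is the usual induction to the Drinfeld center; see [NY] for the normalization. For module functors $\phi$, the formula gives
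$$(I\rho)\circ\phi\cong I(\rho\circ U\phi),\qquad\phi\circ I\rho\cong I(U\phi\circ\rho).\tag{2.1}$$

As usual, $I$ is adjoint to $U$. Let $j:\rho\to UI\rho$ be the inclusion of the summands indexed by units. Then $t\mapsto tj$ is a bijection $\mathrm{Hom}(I\rho,\phi)\to\mathrm{Hom}(\rho,U\phi)$. Its inverse sends $v$ to the intertwiner $\tilde v$ whose $c$-component is $\sqrt{d_c}$ times
$$\rho(Y\lhd\bar c)\lhd c\xrightarrow{v\lhd1}\phi(Y\lhd\bar c)\lhd c\cong\phi(Y)\lhd(\bar c\otimes c)\xrightarrow{1\lhd R_c^*}\phi(Y).$$
Hence $\|\tilde v\|^2\le K\|v\|^2$. If $v$ is the inclusion of $U_i\phi$, then $\tilde v\tilde v^*=\mu$. Therefore
$$\phi\le I(U_i\phi)\quad\text{for every }i.\tag{2.2}$$

Now take $\phi=\iota$, and write $\mathbf B_\infty=\ell^\infty(\mathbf B)/c_0(\mathbf B)$. Put
$$P=\mathrm{End}(U\iota)=\mathbf B_\infty\cap\mathbf B',\qquad Z=\mathrm{End}(\iota)=\{a\in P:ax=xa\text{ for all }x\in G(c),\ c\in\mathcal E\}.$$
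Expand each $R_c(1)$ in a Pimsner–Popa basis of $G(\bar c)$. This gives a finite set $X$ of vectors, lying in the bimodules $G(c)$ with $c$ simple and not a unit, such that
$$\tilde v\tilde v^*=\Lambda(vv^*),\qquad\text{where }\ \Lambda(a)=a+\Lambda_0(a),\quad\Lambda_0(a)=\sum_{x\in X}\langle x,ax\rangle .$$
In particular $\Lambda(P)\subseteq Z$ and $\Lambda(1)=K$.

For a projection $p\in P$, let $p\iota$ be the corresponding summand of $U\iota$. Write $w_p=\tilde v:I(p\iota)\to\iota$, where $v$ is the inclusion of $p\iota$.

**Lemma 2.2.** *We have $\|w_p^*w_p-1\|^2\le K\|p\Lambda_0(p)p\|$. If the right side is less than $1$, then $I(p\iota)\cong q\iota$ for a projection $q\in Z$ with $q\ge p$.*

*Proof.* Under the adjunction, $w_p^*w_p-1$ corresponds to $t=w_p^*v-j$. Since $w_pj=v$, we have $t^*t=p\Lambda(p)p-p=p\Lambda_0(p)p$. This gives the estimate. If $w_p^*w_p$ is invertible, use the polar decomposition of $w_p$. Its range projection $q$ is the support of $\Lambda(p)\ge p$. ∎

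### 2.2. Results from the literature

**(F1)** Algebras in $\mathsf{TAF}$ are quasidiagonal and have real rank zero, cancellation, and strict comparison of projections. Their $K_0$-groups have dense image in the continuous affine functions on the trace simplex. Let $A,B\in\mathsf{TAF}$, and let $\underline K$ denote total K-theory.

- Two $*$-functors $\mathrm{Mod}(A)\to\mathrm{Mod}(B)_\infty$ that induce the same map $\underline K(A)\to\prod\underline K(B)/\bigoplus\underline K(B)$ are isomorphic. This is the sequential form of Lin's uniqueness theorem for almost multiplicative maps [Li, Theorem 5.1], whose constants do not depend on the target.
- A class in $KK(A,B)$ that is an order isomorphism on $K_0$ is induced on $\underline K$ by a $*$-functor $\mathrm{Mod}(A)\to\mathrm{Mod}(B)$ [Da].

**(F2)** [GN] Suppose a unital approximate morphism is isomorphic to its reindexing along every map $\mathbb N\to\mathbb N$ that tends to infinity. Then it is isomorphic to $\iota\phi$ for a unital morphism $\phi$. If unital morphisms satisfy $\psi\phi\approx\mathrm{id}$ and $\phi\psi\approx\mathrm{id}$, then the actions are equivalent.

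**(F3)** [AKK] The category $KK^{\mathcal C}$ is triangulated by mapping cones. It is universal for homotopy invariant, stable, split exact functors on separable, possibly nonunital, $\mathcal C$-algebras. Hence each realization descends to a functor $KK^{\mathcal C}\to KK$. This defines the maps induced by $\kappa$ in Theorem A.

**(F4)** [GKN] Let $S$ be a separable unital algebra with an action $G$, and put $H_S=\ell^2\otimes S$. A *representation* $\Theta$ of $F$ on $H_S$ is an equivariant, possibly degenerate, correspondence structure. It is recorded by operators $\Theta_c(x):H_S\to H_S\boxtimes G(c)$ for $x\in F(c)$.

Every class in $KK^{\mathcal C}(A,S)$ is given by a *Cuntz pair* $(\Theta^+,\Theta^-)$, meaning that all $\Theta_c^+(x)-\Theta^-_c(x)$ are compact. If the class is zero, then there is a representation $\Theta$ such that unitaries in $1+\mathcal K$ asymptotically conjugate $\Theta^+\oplus\Theta$ to $\Theta^-\oplus\Theta$.

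## 3. Split actions

**Definition 3.1.** An action is *split* for $\mathcal Q$ if $\Lambda(p)=1$ for some projection $p\in P$.

In this case $p\Lambda_0(p)p=0$. So $w_p$ is unitary by Lemma 2.2, and $\iota\cong I(p\iota)$. For a group action $\alpha$ and $\mathcal Q=(1)$, we have $\Lambda(p)=\sum_g\alpha_g(p)$.

**Example 3.2.** Let $\mathcal Q$ be complete. For a finite dimensional action, $\mathrm{Mod}(\mathbf A)$ is a direct sum of module categories $\mathcal E_{i\bullet}=\bigoplus_j\mathcal E_{ij}$. Let $p$ be the central projection selecting the object $1_i$ in each summand. At a simple object $Y$, only $c=Y$ contributes to $\Lambda(p)$, and the conjugate equations give $\Lambda(p)=1$.

In an inductive limit we may choose $X$ at the first stage. The projections from the successive stages then form a central sequence with $\Lambda(p)=1$. Hence AF-actions are split. The same argument applies to inductive limits of actions $F_n\otimes\mathrm{id}_{C_n}$, with $F_n$ finite dimensional and $C_n$ any separable unital algebra.

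Call a plain functor $\beta$ *compatible* if $\beta(A)\cong B$ and $\beta(-\lhd c)\approx\beta(-)\lhd c$ for all $c\in\mathcal E$.

**Lemma 3.3.** *Let $F$ be split and $G$ arbitrary.*

1. *Approximate morphisms $\xi,\xi'$ from $F$ to $G$ with $U\xi\cong U\xi'$ are isomorphic.*
2. *If $\beta$ is compatible, there is a unital morphism $\phi:F\to G$ with $U\phi\approx\beta$.*

*Proof.* Write $\iota_A\cong I\rho$. A subscript $\infty$ on a functor denotes its termwise extension to sequences.

(1) By (2.1), $\xi_\infty\circ\iota_A\cong I((U\xi)_\infty\circ\rho)$, and likewise for $\xi'$. So the constant sequences $\xi$ and $\xi'$ are isomorphic in $(\mathrm{Mod}(B)_\infty)_\infty$. Take a slow diagonal.

(2) Put $\xi=I(\beta_\infty\circ\rho)$. Compatibility and a fast diagonal give $\beta_\infty(\rho(-))\lhd c\cong\beta_\infty(\rho(-)\lhd c)$. Hence
$$U\xi\cong\beta_\infty\circ UI\rho\cong\iota\beta .$$
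Every reindexing of $\xi$ also has underlying functor isomorphic to $\iota\beta$. By (1) it is isomorphic to $\xi$. Apply (F2). ∎

**Proof of Theorem D.** Necessity is clear. Conversely, the Morita equivalences form a compatible plain equivalence $\beta$, and $\beta^{-1}$ is compatible too. Lemma 3.3(2) gives unital morphisms $\phi,\psi$ with $U\phi\approx\beta$ and $U\psi\approx\beta^{-1}$. Lemma 3.3(1) gives $\psi\phi\approx\mathrm{id}$ and $\phi\psi\approx\mathrm{id}$. Apply (F2). ∎

**Remark 3.4.** Suppose that all $A_i$ and $B_i$ are AF. By Elliott's existence and uniqueness theorems, an isomorphism of pointed invariants is induced by a compatible plain equivalence. The realizations of an AF-action are AF [CHJ, §4.1]. Thus Example 3.2 and Theorem D recover [CHJ, Theorem A].

## 4. Tracial splitting

In this section all $B_i$ belong to $\mathsf{TAF}$, and we are in one of two situations:

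- (a) $\mathcal Q=(1)$ and $G$ is strongly outer;
- (b) $\mathcal Q$ is complete.

### 4.1. Free traces

For a bounded tracial functional $\tau$ on $\mathbf B$, let $(c\cdot\tau)(b)$ be the trace $\mathrm{Tr}_\tau$ of the left action of $b$ on $G(c)$. Call $\tau$ *invariant* if $c\cdot\tau=d_c\,\tau(1_{B_i}\,\cdot)$ for all $c\in\mathcal E_{ij}$. Put
$$\hat\tau=K^{-1}\sum_{c\in\mathrm{Irr}(\mathcal E)}d_c\,(c\cdot\tau).$$
The fusion coefficients satisfy $\sum_cN_{ac}^ed_c=d_ad_e$. So $\tau\mapsto\hat\tau$ is a positive, weak\* continuous projection onto the invariant functionals. There is a constant $C$ such that
$$\tau\le K\hat\tau\quad\text{and}\quad\|\hat\tau\|\le C\|\tau\|\qquad\text{for }\tau\ge0.\tag{4.1}$$

Let $T$ be the compact convex set of invariant tracial states. A *limit trace* is a trace $\sigma_\omega=\lim_\omega\sigma_n$ on $\mathbf B_\infty$, where $\sigma_n\in T$ and $\omega$ is a free ultrafilter. If $a\in Z$, then $b\mapsto\sigma_\omega(ab)$ is invariant, because $a$ acts on each $G(c)$ in the same way from both sides.

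Call a positive trace $\tau$ *free* if $L^2(G(c),\tau)$ has no nonzero central vector for any simple $c$ that is not a unit.

**Lemma 4.1.** *There is $\gamma_0>0$ with the following property. For each $\sigma\in T$ there is a central projection $z\in\pi_\sigma(\mathbf B)''$ such that $\sigma(z)\ge\gamma_0$ and $\sigma(z\,\cdot)$ is free.*

*Proof.* For a dense sequence of unitaries $u_k\in\mathbf B$, put
$$V=\tfrac12\mathrm{id}+\sum_{k\ge1}2^{-k-2}(\mathrm{Ad}\,u_k+\mathrm{Ad}\,u_k^*).$$
On each $L^2(G(c),\tau)$, the powers of $V$ converge strongly to the projection onto the central vectors. So $\tau$ is free exactly when $\tau(\langle V^nx,V^nx\rangle)\to0$ for countably many fixed vectors $x$. Hence the set $\Omega$ of free extreme tracial states is Borel, and every integral of traces in $\Omega$ is free. This settles case (a), with $z=1$.

In case (b), first let $\sigma$ be extreme in $T$, and put $N=\pi_\sigma(\mathbf B)''$. An extreme point of the compact convex set $\{\tau\ge0:\hat\tau=\sigma\}$ is a multiple of an extreme trace. It is dominated by $K\sigma$, so $N$ has a minimal central projection $z_0$. By invariance, the left action on $G_N(c)=G(c)\boxtimes_{\mathbf B}N$ extends normally to $N$. Thus $\mathcal E$ acts on $N$.

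Let $R=z_0N$. Let $\mathcal L$ consist of the finite direct sums of summands of the $R$-$N$ bimodules $z_0G_N(c)$. Central vectors in $z_0G_N(c)z_0$ have scalar inner products, and this module is finitely generated projective over $R$. So they form a finite dimensional space. By duality, all morphism spaces of $\mathcal L$ are finite dimensional.

Thus $\mathcal L$ is a finitely semisimple $\mathcal E$-module category, generated by the simple object $R$. Since $\mathcal Q$ is complete, Ostrik's theorem gives $\mathcal L\simeq\mathcal E_{i\bullet}$ for some $i$. Let $Y\in\mathcal L$ correspond to $1_i$. Then $Y$ is simple, and $\mathrm{Hom}(Y,Y\lhd c)=0$ for every simple $c$ that is not a unit.

The right central support $z$ of $Y$ is a minimal central projection. A nonzero central vector $\xi\in L^2(G(c),\sigma(z\,\cdot))$ has scalar inner product, so it lies in $G_N(c)$. It gives a nonzero intertwiner $y\mapsto y\boxtimes\xi$ from $Y$ to $Y\lhd c$. Therefore $\tau=\sigma(z\,\cdot)/\sigma(z)$ belongs to $\Omega$. Since $\hat\tau\le\sigma/\sigma(z)$, extremality gives $\hat\tau=\|\hat\tau\|\sigma$. By (4.1), $\sigma\ge\gamma_0\tau$ with $\gamma_0=(KC)^{-1}$.

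For general $\sigma\in T$, let $m_\sigma$ be its unique representing measure on the extreme tracial states of $\mathbf B$. Write $\sigma$ as an integral of extreme points $\sigma'$ of $T$. By uniqueness, $m_\sigma$ is the corresponding integral of the $m_{\sigma'}$, so $m_\sigma(\Omega)\ge\gamma_0$. Take $z$ to be the support of $\int_\Omega\tau\,dm_\sigma(\tau)$. ∎

### 4.2. One trace at a time

Tracial rank zero provides finite dimensional subalgebras $D_n\subseteq\mathbf B$, with units $q_n$, such that for all $b\in\mathbf B$
$$\|[q_n,b]\|\to0,\qquad\mathrm{dist}(q_nbq_n,D_n)\to0,\qquad\sup_\tau\tau(1-q_n)\to0 .$$
The algebra $P_n=D_n'\cap q_n\mathbf Bq_n$ is a finite direct sum of corners of the $B_i$. Any bounded sequence with terms in $P_{m(n)}$, where $m(n)\to\infty$, defines an element of $P$.

**Lemma 4.2.** *Let $h\in P$ be self-adjoint. To closed sets $J\subseteq\mathbb R$ one can assign projections $e_J\in P$ commuting with $h$, with disjoint sets going to orthogonal projections, so that for continuous $g$:*

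1. *$g(h)e_J=0$ if $g$ vanishes on $J$;*
2. *$\sigma_\omega(e_Jb)\ge\sigma_\omega(g(h)b)$ if $0\le g\le\chi_J$, $b\in\mathbf B_+$ and $\sigma_\omega$ is a limit trace.*

*Proof.* Let $m(n)\to\infty$ so slowly that $h_n$ asymptotically commutes with the unit ball of $D_{m(n)}$. Then $q=(q_{m(n)})$ commutes with $h$. By averaging and real rank zero, $qh$ is represented by self-adjoint elements $h_n'\in P_{m(n)}$ with finite spectrum. Take $e_J=(\chi_J(h_n'))$, and use $\sigma_\omega(1-q)=0$. ∎

Put $\eta=1/(4K)$.

**Lemma 4.3.** *There is $\gamma>0$ such that for each $\sigma\in T$ some projection $e\in P$ satisfies*
$$\|e\Lambda_0(e)e\|\le\eta,\qquad\liminf_n\sigma(e_n)\ge2\gamma .$$

*Proof.* Let $N=\pi_\sigma(\mathbf B)''$, and take $z$ from Lemma 4.1. Regard $\xi=\bigoplus_{x\in X}x$ as a vector in the corresponding direct sum $H$ of bimodules $L^2(G(c),\sigma)$. Then $\|\xi\|^2\le K$. For a projection $p$ we have $\|p\xi p\|^2=\sigma(p\Lambda_0(p)p)$.

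We first make an observation. If $D\subseteq zN$ is finite dimensional with unit $q$, then no nonzero vector of $qHq$ commutes with $D'\cap qNq$. Indeed, cutting such a vector with matrix units gives a nonzero $\xi'\in fHf$ commuting with $fNf$, for a minimal projection $f\in D$. After a central cutdown, there are finitely many partial isometries $v_k$ with $v_1=f$, $v_k^*v_k\le f$ and $\sum v_kv_k^*$ a central projection. Then $\sum v_k\xi'v_k^*$ is a nonzero central vector, contradicting freeness.

Fix $n$ so large that $\sigma(zq_n)\ge\gamma_0/2$. Let $\{f_k\}$ be a finite partition of $zq_n$ in $zP_n''$, and suppose $\xi_0=\sum f_k\xi f_k$ is nonzero. Apply the observation to the algebra $D$ generated by $zD_n$ and the $f_k$. It shows that $0$ lies in the closed convex hull of the conjugates of $\xi_0$ by unitaries of the relative commutant of $D$.

So one such unitary $u$, which we may take with finite spectrum, satisfies $\mathrm{Re}\langle u\xi_0u^*,\xi_0\rangle\le\frac23\|\xi_0\|^2$. Refine the partition by the spectral projections of $u$. This replaces $\xi_0$ by a compression of $\frac12(\xi_0+u\xi_0u^*)$, whose squared norm is at most $\frac56\|\xi_0\|^2$. By iteration, for any $\delta>0$ we can arrange $\sum\|f_k\xi f_k\|^2<\delta$.

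Let $p$ be the sum of a random set of the $f_k$, each chosen independently with probability $t=\eta\gamma_0/(4K)$. Then
$$\mathbb E\big(\sigma(p)-\eta^{-1}\|p\xi p\|^2\big)\ \ge\ \frac{t\gamma_0}2-\frac{t^2K+\delta}\eta\ =\ \frac{t\gamma_0}4-\frac\delta\eta .$$
Put $\gamma=t\gamma_0/10$ and take $\delta$ small. Some choice of $p$ makes the expression exceed $2\gamma$. By Kaplansky density and real rank zero, some projection $p_n\in P_n$ does so too.

Let $p=(p_n)\in P$ and $h=p\Lambda_0(p)p\in P$. Apply Lemma 4.2 to $h+1-p$ and $J=[-\eta,\eta]$, obtaining $e$. By 4.2(1), $e\le p$ and $\|ehe\|\le\eta$. Hence $\|e\Lambda_0(e)e\|\le\eta$.

For $g(s)=\max(0,1-|s|/\eta)$ we have $g(h+1-p)\ge p-\eta^{-1}h$. The trace estimate now follows from 4.2(2). ∎

### 4.3. Gluing

The next lemma is a weak equivariant form of uniform property $\Gamma$. For group actions, stronger statements follow from equivariant $\mathcal Z$-stability [OA]. We give a direct argument for fusion categories.

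**Lemma 4.4.** *Given $b_1,\dots,b_L\in\mathbf B_+$ and $\varepsilon>0$, there are orthogonal projections $e^1,\dots,e^L\in P$ such that $e^kG(c)e^l=0$ for all $c$ and all $k\ne l$, and*
$$\sigma_\omega(e^kb_k)\ge\tfrac3{4L}\,\sigma_\omega(b_k)-\varepsilon\qquad\text{for all limit traces }\sigma_\omega.$$

*Proof.* *Step 1: an element of $Z$ with positive variance.* Put $\theta=1/(2K^4)$. By (F1), choose a projection $f_n\in P_n$ whose normalized traces in every simple summand lie within $1/n$ of $\theta$. Then $f=(f_n)$ belongs to $P$, and $\sigma_\omega(fb)=\theta\sigma_\omega(b)$ for $b\in\mathbf B$.

Let $y=\Lambda(f)=w_fw_f^*\in Z$, so that $f\le y\le K$. Fix $b\in\mathbf B_+$. The functional $\sigma_\omega(\cdot\,b)$ is a positive trace on $P$, so
$$\sigma_\omega(y^2b)\ge\sigma_\omega(fb)=\theta\sigma_\omega(b).$$
By invariance, the trace of $b$ acting on $UI(f\iota)$ is $K\theta\sigma_\omega(b)$. Since $w_f$ intertwines $b$ and $\|w_f\|^2\le K$, we get
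$$\sigma_\omega(yb)\le K^2\theta\sigma_\omega(b).$$
Thus, under the normalization of $\sigma_\omega(\cdot\,b)$, the variance of $y$ is at least $\theta-K^4\theta^2=\theta/2$.

Let $y'$ be an independent copy of this random variable. Use $|\mathbb E\,e^{isy}|^2=\mathbb E\cos(s(y-y'))$ and the inequality $\cos u\le1-u^2/3$ for $|u|\le1$. For $0<|s|\le1/K$ we obtain
$$|\sigma_\omega(e^{isy}b)|\le\lambda_s\,\sigma_\omega(b),\qquad\lambda_s=(1-\theta s^2/3)^{1/2}<1.\tag{4.2}$$

*Step 2: a contraction estimate.* Put $\|a\|_T=\sup_{\sigma\in T}|\sigma(a)|$ for $a\in\mathbf B$. The functional $\varphi=\sigma_\omega(e^{isy}\,\cdot)$ on $\mathbf B$ is tracial and invariant. By (4.2), its density with respect to $\sigma=\sigma_\omega|_{\mathbf B}$ is central and has norm at most $\lambda_s$.

So $\varphi$ is a norm limit of finite sums $\sum\zeta_l\tau_l$, where $|\zeta_l|\le\lambda_s$, the $\tau_l$ are positive traces, and $\sum\tau_l=\sigma$. Applying $\tau\mapsto\hat\tau$, we may take the $\tau_l$ to be invariant. Hence $|\varphi(a)|\le\lambda_s\|a\|_T$. This holds for all limit traces, so
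$$\limsup_l\|e^{isy_l}a\|_T\le\lambda_s\|a\|_T\qquad(a\in\mathbf B).\tag{4.3}$$

*Step 3: equidistribution.* Fix $M$ and put $s=1/(KM)$. Let $h\in Z$ be self-adjoint, and replace it by $h+(y_{l(n)})_n$ with $l(n)$ growing fast. The new summand lies in $Z$ and commutes with $h$. By (4.3), this multiplies each of the quantities
$$\limsup_n\|e^{imsh_n}b_k\|_T\qquad(1\le|m|\le M,\ 1\le k\le L)$$
by at most $\lambda_s$. Starting from $h=0$ and repeating, we make all of them as small as we wish.

Choose continuous functions $0\le g_k\le1$ on the circle, with disjoint supports and means at least $3/(4L)$. Approximate them by trigonometric polynomials, and let $M$ bound the degrees. The previous paragraph gives a self-adjoint $h\in Z$ with
$$\sigma_\omega(g_k(e^{ish})b_k)\ge\tfrac3{4L}\sigma_\omega(b_k)-\varepsilon .$$
Apply Lemma 4.2 to $h$ and the sets $J_k=\{u:e^{isu}\in\mathrm{supp}\,g_k\}$, and put $e^k=e_{J_k}$. The trace estimate is 4.2(2).

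Finally, choose continuous functions $g_k'$ with disjoint supports that equal $1$ on $J_k$. For $x\in G(c)$ and $k\neq l$, we have $e^kxe^l=e^kg_k'(h)\,x\,g_l'(h)e^l=0$, because $h$ commutes with $x$. ∎

### 4.4. The splitting theorem

For $Y\in\mathrm{Mod}(\mathbf B)$ put $|Y|=\sup_{\sigma\in T}\mathrm{Tr}_\sigma(1_Y)$. By (4.1), $\mathrm{Tr}_\tau(1_Y)\le KC|Y|$ for every tracial state $\tau$.

Suppose $\iota\cong\lambda\oplus I\rho$, and let $\xi$ be an approximate morphism into $G$. Taking a fast diagonal of $\lambda_\infty\circ\xi$ and $\rho_\infty\circ U\xi$ gives, by (2.1), a decomposition
$$\xi\cong(\lambda\star\xi)\oplus I(\rho\star U\xi).\tag{4.4}$$
Here $(\lambda\star\xi)(Y)_n=\lambda(\xi(Y)_n)_{n'}$, and $n'$ may be taken as large as we like in terms of $n$.

**Theorem 4.5.** *There is a decomposition $\iota\cong\iota_0\oplus I\rho_0$ with $|\iota_0(\mathbf B)_n|\to0$.*

*Proof.* Fix a finite set $\mathcal F\subseteq\mathbf B$ and $\varepsilon>0$. Let $\mathcal P$ be the set of projections $p\in\mathbf B$ with
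$$\|[p,b]\|<\varepsilon\ \ (b\in\mathcal F),\qquad\|p\Lambda_0(p)p\|<2\eta .$$
By Lemma 4.3, each $\sigma\in T$ exceeds $\frac32\gamma$ on some member of $\mathcal P$. By compactness and the Hahn–Banach theorem, there are $p_1,\dots,p_L\in\mathcal P$, possibly repeated, with $\frac1L\sum\sigma(p_k)>\frac32\gamma$ for all $\sigma\in T$.

Apply Lemma 4.4 to the $p_k$ with a small tolerance, and put $p=\sum e^kp_k$. This is a projection, and $\sigma_\omega(p)>\gamma$ for all limit traces. For $b\in\mathcal F$ we have $[p,b]=\sum e^k[p_k,b]$, which has norm less than $\varepsilon$. For $x\in X$ we have $pxp=\sum e^kp_kxp_ke^k$. Hence
$$p\Lambda_0(p)p\le\sum_ke^kp_k\Lambda_0(p_k)p_ke^k,$$
and the right side has norm less than $2\eta$. So a late term of a projection lift of $p$ belongs to $\mathcal P$ and has trace greater than $\gamma$ for all $\sigma\in T$.

Let $\mathcal F$ increase and $\varepsilon\to0$. We obtain a projection $p\in P$ with $K\|p\Lambda_0(p)p\|\le\frac12$ and $\sigma_\omega(p)\ge\gamma$ for all limit traces. Lemma 2.2 gives $\iota\cong\iota_1\oplus I(p\iota)$, where $\iota_1=(1-q)\iota$ and $q\in Z$ dominates $p$.

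Each functional $\sigma_\omega((1-q)\,\cdot)$ is an invariant trace of mass at most $1-\gamma$. Therefore
$$\limsup_n|\iota_1(Y)_n|\le(1-\gamma)|Y|\qquad\text{for every }Y .$$
Define $\iota_{k+1}=\iota_1\star\iota_k$. By (4.4) we have $\iota\cong\iota_k\oplus I\rho_k$ for some $\rho_k$, and we can arrange $\limsup_n|\iota_k(\mathbf B)_n|\le(1-\gamma/2)^k$. A fast diagonal with outer index $k$ completes the proof. ∎

## 5. Classification

In Sections 5.1 and 5.2, all $A_i$ and $B_i$ belong to $\mathsf{TAF}$, and $G$ is as in Section 4.

### 5.1. Cancellation and comparison

We begin with a nonequivariant lemma, which is a form of property (SI) [MS].

**Lemma 5.1.** *Let $\rho:\mathrm{Mod}(A_i)\to\mathrm{Mod}(B_i)_\infty$ be a $*$-functor with $\rho(A_i)_n\ne0$ for all $n$. There are $\varepsilon_n>0$ with the following property. If $\zeta$ is a $*$-functor between the same categories and $\sup_\tau\mathrm{Tr}_\tau(\zeta(A_i)_n)\le\varepsilon_n$ for all large $n$, then $\zeta\le\rho$.*

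*Proof.* Let $\mathcal F_k\ni1$ be increasing finite self-adjoint sets of unitaries in $A_i$ with dense union, and fix a pure state $\varphi$. By [MS, Lemma 3.1], for each $k$ there are finitely many $c_l,d_l\in A_i$ such that $\sum\varphi(d_l^*ad_{l'})c_l^*c_{l'}$ is within $1/k$ of $a$ for $a\in\mathcal F_k$. By excision [AAP] and real rank zero, there is a nonzero projection $e_k$ with
$$\Big\|\sum_{l,l'}c_l^*c_{l'}\varphi(d_l^*ad_{l'})-a\Big\|+\sum_{l,l'}\|c_l\|\,\|c_{l'}\|\,\big\|e_kd_l^*ad_{l'}e_k-\varphi(d_l^*ad_{l'})e_k\big\|<\frac2k$$
for $a\in\mathcal F_k$.

Since $A_i$ is simple, a projection lift of $\rho(e_k)$ has nonzero terms for all large $n$. Choose $\varepsilon_n>0$ below all traces of the nonzero projections $\rho(e_k)_n$ with $k\le n$.

For $\zeta$ as in the statement, comparison gives an isometry $s_k$ from $\zeta(A_i)$ into the range of $\rho(e_k)$. Put $v_k=\sum_l\rho(d_l)s_k\zeta(c_l)$. Then $\|v_k^*\rho(a)v_k-\zeta(a)\|\le2/k$ for $a\in\mathcal F_k$. Expanding the square gives $\|\rho(a)v_k-v_k\zeta(a)\|^2\le8/k$. A slow diagonal of $(v_k)$ is an isometric intertwiner. ∎

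Call an approximate plain functor $\beta$ *nonvanishing* if $\beta(A_i)_n\ne0$ for all $i$ and all large $n$. If $\phi$ is a unital approximate morphism, then $U\phi$ is nonvanishing.

**Lemma 5.2.** *Let $\zeta$ be an approximate morphism and $\beta$ a nonvanishing approximate plain functor. Suppose both take values in a separable module subcategory $\mathcal S\subseteq\mathrm{Mod}(B)_\infty$. Then the inclusion of $\mathcal S$ decomposes as $\lambda\oplus I\rho$ with $\lambda\zeta\le I(\rho\beta)$.*

*Proof.* Take $\iota_0,\rho_0$ from Theorem 4.5. Then $\rho_0(\mathbf B)_{n'}\ne0$ for all large $n'$. Since the $B_i$ are simple, $\beta(\mathbf A)_n$ generates $\mathrm{Mod}(\mathbf B)$ for all large $n$. Hence $\rho_0(\beta(\mathbf A)_n)_{n'}\ne0$ once $n'$ is large in terms of $n$.

So (4.4) decomposes the inclusion of $\mathcal S$ as $\lambda'\oplus I\rho'$, with $(\rho'\beta)(\mathbf A)_n\ne0$ for all large $n$. Partition these indices into sets $\mathbb N_1,\dots,\mathbb N_r$ such that $(\rho'\beta)(A_i)_n\ne0$ for $n\in\mathbb N_i$. Let $\varepsilon_n$ be given by Lemma 5.1 on each infinite $\mathbb N_i$.

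Apply (4.4) again, writing $\lambda'\cong\lambda\oplus I\rho''$ with $\lambda=\iota_0\star\lambda'$. By Theorem 4.5 we can arrange $KC\,|\lambda\zeta(\mathbf A)_n|\le\varepsilon_n$. Over $\mathbb N_i$, Lemma 5.1 and (2.2) now give
$$\lambda\zeta\le I(U_i(\lambda\zeta))\le I(\rho'\beta).$$
Take $\rho=\rho'\oplus\rho''$. ∎

**Theorem 5.3.** *Let $\phi,\psi,\zeta$ be approximate morphisms from $F$ to $G$.*

1. *If $\phi\oplus\zeta\cong\psi\oplus\zeta$ and $U\phi$ is nonvanishing, then $\phi\cong\psi$.*
2. *If $U\phi\cong U\zeta\oplus\beta$ with $\beta$ nonvanishing, then $\zeta\le\phi$.*

*Proof.* (1) The functors $U\phi$ and $U\psi$ agree on total K-theory, so they are isomorphic by (F1). Choose $\mathcal S$ containing the ranges of $\phi,\psi,\zeta$ and both isomorphisms. Apply Lemma 5.2 with $\beta=U\phi$. We obtain
$$\lambda\phi\oplus\lambda\zeta\cong\lambda\psi\oplus\lambda\zeta,\qquad I(\rho\,U\psi)\cong I(\rho\,U\phi)\cong\lambda\zeta\oplus\chi$$
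for some $\chi$. Therefore
$$\phi\cong\lambda\phi\oplus\lambda\zeta\oplus\chi\cong\lambda\psi\oplus\lambda\zeta\oplus\chi\cong\psi .$$

(2) Choose $\mathcal S$ containing all the data, and apply Lemma 5.2. Then
$$\phi\cong\lambda\phi\oplus I(\rho\,U\zeta)\oplus I(\rho\beta)\ \ge\ I(\rho\,U\zeta)\oplus\lambda\zeta\cong\zeta .\qquad∎$$

### 5.2. Existence and uniqueness

Define $KK^{\mathcal C}_\infty(A,B)=\varinjlim KK^{\mathcal C}(A,S)$, where the limit runs over the separable module subcategories $\mathrm{Mod}(S)\subseteq\mathrm{Mod}(B)_\infty$. Each approximate morphism $\xi$ has a class $[\xi]$ in this group, and $\iota$ induces a map $\iota_*$ from $KK^{\mathcal C}(A,B)$. Reindexing acts on $KK^{\mathcal C}_\infty(A,B)$ and fixes the image of $\iota_*$. The group is functorial for morphisms in $B$ and for $KK^{\mathcal C}$-classes in $A$.

Call a representation $\Theta$ *quasidiagonal* if there are compact projections $e_n\to1$ strictly with $\|(e_n\boxtimes1)\Theta_c(x)-\Theta_c(x)e_n\|\to0$ for all $c$ and $x$.

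**Lemma 5.4.** *Every representation $\Theta$ of $F$ on $H_S$ is a direct summand of a quasidiagonal representation.*

*Proof.* Use induction for the list $(1)$. The formulas of Section 2.1 also apply to countably generated modules. Let $\Theta_1$ be the restriction of $\Theta$ to $\Theta(1)H_S$. Let $\pi$ be a faithful unital representation of $A$ on $\ell^2$ with infinite multiplicity. It is quasidiagonal, because $A$ is.

By Kasparov's absorption theorem [Ka], $\rho=U\Theta_1\oplus(\pi\otimes1_S)$ is unitarily equivalent to a compact perturbation of $\pi\otimes1_S$. So $\rho$ has asymptotically commuting compact projections $f_n\to1$.

The sequence $f=(f_n)$ is an endomorphism of $\rho$ in the sequence category. A lift of $I(f)$ to compact projections shows that $I\rho$ is quasidiagonal. By (2.2), $\Theta_1\le I\rho$. Add the zero representation on $H_S$ to accommodate $(1-\Theta(1))H_S$. ∎

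**Lemma 5.5.**

1. *For $\kappa\in KK^{\mathcal C}(A,B)$, there are approximate morphisms $\xi^\pm$ with $\iota_*\kappa=[\xi^+]-[\xi^-]$.*
2. *If approximate morphisms satisfy $[\phi]=[\psi]$, then $\phi\oplus\zeta\cong\psi\oplus\zeta$ for some approximate morphism $\zeta$.*

*Proof.* (1) Represent $\kappa$ by a Cuntz pair $(\Theta^+,\Theta^-)$. After adding a common summand, $\Theta^-$ is quasidiagonal with projections $e_n$. The same projections work for $\Theta^+$. Compression gives representations $\xi^\pm$ on the object $Y=(e_nH_B)_n$ of $\mathrm{Mod}(B)_\infty$.

Choose $S$ large enough that $Y$, the $\xi^\pm$ and the vectors $(e_nh)_n$ for $h\in H_B$ are defined over $S$. These vectors generate a closed submodule $Y_0\cong H_B\boxtimes_\iota S$. On it, $\xi^\pm$ restricts to $\Theta^\pm\boxtimes1$.

Each $\xi^+_c(x)-\xi^-_c(x)$ is a norm limit of finite rank operators formed from vectors of $Y_0$ and $Y_0\boxtimes G(c)$. Hence the module $\{f\in C([0,1],Y):f(0)\in Y_0\}$ carries a homotopy from $\iota_*\kappa$ to $[\xi^+]-[\xi^-]$. Finally, discard the degenerate parts of $\xi^\pm$.

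(2) The equality holds in some $KK^{\mathcal C}(A,S)$. View $(\phi,\psi)$ as a Cuntz pair with compact images, and take $\Theta$ and unitaries $u_m\in1+\mathcal K$ from (F4). By Lemma 5.4 we may assume that $\Theta$ is quasidiagonal.

Choose its compact projections far enough out that, together with matrix truncations of the first summand, they asymptotically commute with $u_m$. Compress by them and discard the degenerate parts. This gives an isomorphism $\phi\oplus\zeta\cong\psi\oplus\zeta$ in $\mathrm{Mod}(S)_\infty$, where $\phi$ and $\psi$ are constant in $m$. Take a slow diagonal. ∎

**Theorem 5.6.**

1. *Unital morphisms $\phi,\psi:F\to G$ with $[\iota\phi]=[\iota\psi]$ are approximately unitarily equivalent.*
2. *Suppose $\kappa\in KK^{\mathcal C}(A,B)$ induces order isomorphisms $K_0(A_i)\cong K_0(B_i)$ and sends $[A]$ to $[B]$. Then $\iota_*\kappa=[\iota\phi]$ for a unital morphism $\phi$.*

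*Proof.* Part (1) follows from Lemma 5.5(2) and Theorem 5.3(1).

For (2), write $\iota_*\kappa=[\xi^+]-[\xi^-]$. By (F1), some plain functor $\beta$ induces the same maps as $\kappa$ on the groups $\underline K(A_i)$. By (F1) again, $U\xi^+\cong U\xi^-\oplus\iota\beta$. Theorem 5.3(2) gives $\xi^+\cong\xi^-\oplus\xi$, and then $[\xi]=\iota_*\kappa$.

Cancellation of projections shows that $\xi$ is unital. Every reindexing of $\xi$ has the same class as $\xi$. By Lemma 5.5(2) and Theorem 5.3(1), it is isomorphic to $\xi$. Apply (F2). ∎

### 5.3. Proofs of the main theorems

**Proof of Theorem A.** An equivalence of actions provides $\kappa$. Conversely, let $\kappa$ be given. Take $\mathcal Q=(1)$ in case (a), and a complete list in case (b).

Theorem 5.6(2) gives unital morphisms $\phi:F\to G$ and $\psi:G\to F$ with $[\iota\phi]=\iota_*\kappa$ and $[\iota\psi]=\iota_*\kappa^{-1}$. Writing Kasparov products as compositions, we have
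$$[\iota\psi\phi]=(\psi_\infty)_*[\iota\phi]=(\psi_\infty)_*\iota_*\kappa=[\iota\psi]\circ\kappa=\iota_*(\kappa^{-1}\circ\kappa)=[\iota].$$
By Theorem 5.6(1), $\psi\phi\approx\mathrm{id}$. By symmetry, $\phi\psi\approx\mathrm{id}$. Apply (F2). ∎

**Proof of Theorem C.** Necessity is clear. Let $\alpha$ be an isomorphism of pointed invariants, and take $\mathcal Q$ complete. The AF-algebras $A_i$ and $B_i$ have isomorphic ordered $K_0$-groups. So they are Morita equivalent, and all of them belong to $\mathsf{TAF}$.

By Example 3.2, Remark 3.4 and Lemma 3.3(2), some unital morphism $\phi:F\to G$ induces $\alpha$. Realization commutes with mapping cones, and all the $K_1$-groups vanish. Hence every realization of the cone of $\phi$ has zero K-theory.

Since $G$ is in the bootstrap class, the exact triangle of $\phi$ gives $\kappa\in KK^{\mathcal C}(B,A)$ with $[\phi]\circ\kappa=1_B$. This class induces $\alpha^{-1}$. By Theorem 5.6(2), there is a unital morphism $\psi:G\to F$ with $[\iota\psi]=\iota_*\kappa$.

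Then $[\iota\phi\psi]=[\iota]$, so $\phi\psi\approx\mathrm{id}$ by Theorem 5.6(1). The functor $U(\psi\phi)$ induces the identity on $K_0(\mathbf A)$, and $\mathbf A$ is AF. So $U(\psi\phi)\approx\mathrm{id}$, and Lemma 3.3(1) gives $\psi\phi\approx\mathrm{id}$. Apply (F2). ∎

## 6. Examples

### 6.1. Torsion-free fusion categories

**Proof of Corollary B.** For a torsion-free category the list $(1)$ is complete. Every connected realization is therefore Morita equivalent to the algebra itself, and hypothesis (b) of Theorem A holds. The pointed invariant is determined by the ordered group $K_0$, its order unit, and its module structure over the fusion ring. A $KK^{\mathcal C}$-class automatically respects the module structure. ∎

The next result extends the uniqueness statement of [CHJ, §5.1] to actions that are not assumed to be inductive limits.

**Corollary 6.1.** *Let $\mathcal C$ be torsion-free, and let $A$ be an infinite dimensional unital AF-algebra whose $K_0$-group is an ordered subgroup of $\mathbb R$. If $A$ admits an AF-action $F$, then every action on $A$ in the bootstrap class is equivalent to $F$.*

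*Proof.* The algebra $A$ is simple and has a unique tracial state. This trace is invariant under every action, by Section 4.1. So each $c$ acts on $K_0(A)\subseteq\mathbb R$ as multiplication by $d_c$, and all actions have the same pointed invariant. Apply Theorem C. ∎

This applies to $\mathsf{Fib}$ and the AF-algebra with $K_0=\mathbb Z+\frac{1+\sqrt5}2\mathbb Z$, using the AF-action constructed in [CHJ, §5.1].

### 6.2. Actions that are not outer

For an action $F$ on a simple algebra $A$, let $\mathcal D_F\subseteq\mathrm{Bim}(A)$ be the full subcategory of summands of the bimodules $F(c)$. This is a unitary fusion category, and its inclusion is an outer action on $A$.

**Corollary 6.2.** *Let $F$ and $G$ be actions on infinite dimensional simple AF-algebras, and suppose all their realizations are AF. They are equivalent if and only if there are*

- *a unitary tensor equivalence $\Phi:\mathcal D_F\to\mathcal D_G$ with $\Phi\circ F$ unitarily monoidally isomorphic to $G$, and*
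- *a $KK^{\mathcal D_F}$-equivalence between the resulting actions of $\mathcal D_F$ on $A$ and $B$ that induces an isomorphism of their pointed invariants.*

*Proof.* An equivalence of actions supplies these data by conjugation. For the converse, it suffices to verify hypothesis (b) of Theorem A for the two outer actions. An equivalence between them then restricts along $F$ to an equivalence of $F$ with $G$.

Let $Q'$ be a connected Q-system in $\mathcal D_F$. Its realization is simple [Iz1]. It is also the endomorphism algebra of a $\mathcal D_F$-module functor ${}_{Q'}\mathcal D_F\to\mathrm{Mod}(A)$; see [CHJ, §3.2].

Every object of $\mathcal D_F$ is a summand of some $F(c)$. So this functor has the same endomorphisms when it is regarded as a $\mathcal C$-module functor. Its domain is ${}_Q\mathcal C$ for some Q-system $Q$ in $\mathcal C$. Hence $|Q'|$ is a corner of a matrix algebra over $|Q|_F$, and is therefore AF. The same argument applies to $G$. ∎

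## References

[AAP] C. Akemann, J. Anderson, G. Pedersen, *Excising states of C\*-algebras*, Canad. J. Math. 38 (1986).

[AKK] Y. Arano, K. Kitamura, Y. Kubota, *Tensor category equivariant KK-theory*, Adv. Math. 453 (2024).

[Bl] B. Blackadar, *Symmetries of the CAR algebra*, Ann. of Math. 131 (1990).

[CETWW] J. Castillejos, S. Evington, A. Tikuisis, S. White, W. Winter, *Nuclear dimension of simple C\*-algebras*, Invent. Math. 224 (2021).

[CHJ] Q. Chen, R. Hernández Palomares, C. Jones, *K-theoretic classification of inductive limit actions of fusion categories on AF-algebras*, Comm. Math. Phys. 405 (2024).

[CHJP] Q. Chen, R. Hernández Palomares, C. Jones, D. Penneys, *Q-system completion for C\* 2-categories*, J. Funct. Anal. 283 (2022).

[Da] M. Dadarlat, *Morphisms of simple tracially AF algebras*, Internat. J. Math. 15 (2004).

[DE] M. Dadarlat, S. Eilers, *On the classification of nuclear C\*-algebras*, Proc. London Math. Soc. 85 (2002).

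[Ga] E. Gardella, *A classification theorem for amenable, strongly outer actions*, arXiv:2612.11494.

[GKN] S. Girón Pacheco, K. Kitamura, R. Neagu, *The stable uniqueness theorem for unitary tensor category equivariant KK-theory*, arXiv:2410.23935.

[GN] S. Girón Pacheco, R. Neagu, *An Elliott intertwining approach to classifying actions of C\*-tensor categories*, arXiv:2310.18125.

[GS] S. Girón Pacheco, G. Szabó, *Classification of anomalous actions of finite groups with the Rokhlin property*, arXiv:2608.09517.

[Iz1] M. Izumi, *Inclusions of simple C\*-algebras*, J. Reine Angew. Math. 547 (2002).

[Iz2] M. Izumi, *Finite group actions on C\*-algebras with the Rohlin property, I*, Duke Math. J. 122 (2004).

[Ka] G. Kasparov, *Hilbert C\*-modules: theorems of Stinespring and Voiculescu*, J. Operator Theory 4 (1980).

[Li] H. Lin, *Classification of simple C\*-algebras of tracial topological rank zero*, Duke Math. J. 125 (2004); arXiv:math/0011079.

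[MS] H. Matui, Y. Sato, *Strict comparison and Z-absorption of nuclear C\*-algebras*, Acta Math. 209 (2012).

[NY] S. Neshveyev, M. Yamashita, *Drinfeld center and representation theory for monoidal categories*, Comm. Math. Phys. 345 (2016).

[OA] OpenAI, *Equivariant Jiang–Su stability for amenable actions in the unital stably finite case*, preprint (2026).

[Po] S. Popa, *Classification of amenable subfactors of type II*, Acta Math. 172 (1994).
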